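\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\OO}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\SSS}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\hh}{\check h}
\newcommand{\Gn}{G_n^\vee}
\newcommand{\Ls}{\Lambda^\sharp}
\newcommand{\Lo}{\Lambda^\circ}
\newcommand{\pH}{{}^p\mathcal H}
\newcommand{\Hk}{\mathrm H}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\aff}{\mathrm{aff}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Twisted Theta Sheaves}
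\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a replacement for the constant sheaf among twisted sheaves on $\Bun_G$, for every simple simply connected group $G$, every order of twisting and every curve. It is a semisimple perverse sheaf with the Hecke property for the principal $SL_2$ of the twisted dual group. This answers a question of Lysenko. On the projective line, Singh used such a replacement to study the twisted derived Satake category. We turn the property that makes his sheaf work into a local condition, and show that the top perverse cohomology of a suitable Eisenstein series satisfies it.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and notation}

Let $X$ be a smooth connected projective curve over an algebraically closed field $k$, and let $G$ be a simple simply connected group. The simplest automorphic sheaf on $\Bun_G$ is the constant sheaf. A Hecke functor multiplies it by the intersection cohomology of a Schubert variety, which is a representation of the dual group graded by the principal $SL_2$. On a metaplectic cover, the role of the constant function is taken by the theta functions of Kubota and Kazhdan--Patterson \cite{KP}, which are residues of Eisenstein series. This paper is about the corresponding sheaves.

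We use the setting of \cite{FL} and \cite{Ly3}. Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$, with Weyl group $W$ and simple roots $\alpha_i$. Put $\Lambda=X_*(T)$, and let $\hh$ be the dual Coxeter number. Define $\iota:\Lambda\to X^*(T)$ by
\begin{equation}\label{killing}
2\hh\,\iota(\lambda)=\sum_{\alpha}\langle\alpha,\lambda\rangle\alpha ,
\end{equation}
where the sum is over all roots. Then $\iota(\alpha^\vee)=q_\alpha\alpha$ with $q_\alpha\in\{1,2,3\}$. Fix $n\geq1$ such that $N=2\hh n$ is invertible in $k$. Put $n_\alpha=n/\gcd(n,q_\alpha)$, $n_i=n_{\alpha_i}$, and
$$\Ls=\{\lambda\in\Lambda\mid \iota(\lambda)\in nX^*(T)\},\qquad \Lo=\bigoplus_i\mathbb Z\,n_i\alpha_i^\vee .$$
The twisted dual group $\Gn$ has weight lattice $\Ls$, roots $n_\alpha\alpha^\vee$ and coroots $\alpha/n_\alpha$. So $\Lo$ is its root lattice, and $\Gamma=\Ls/\Lo$ is the character group of its center. For $\lambda\in\Ls$ put
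$$a(\lambda)=\sum_{\alpha>0}\langle\alpha,\lambda\rangle/n_\alpha .$$
If $V$ is a representation of $\Gn$ with weight spaces $V^\nu$, then $V_j=\bigoplus_{a(\nu)=j}V^\nu$ is the grading by the principal $SL_2$.

We work with constructible $\Ql$-complexes and ignore Tate twists. Let $L$ be the line bundle on $\Bun_G$ with fiber $\det R\Gamma(X,\g_F)^{-1}$ at $F$. Let $\LL_\zeta$ be a Kummer local system of order $N$ on $\Gm$. For a stack $Y$ over $\Bun_G$, a \emph{twisted complex} on $Y$ is a complex on the punctured total space of $L|_Y$ that is equivariant against $\LL_\zeta$. These form a category $D(Y)$. It is equivalent to the category defined in \cite{Ly3} by the gerbe of $N$-th roots of $L$. On stacks over $X$ we shift the perverse $t$-structure by one, so that $M\boxtimes\Ql$ is perverse whenever $M$ is.

Let $\OO=k[[t]]$, $\K=k((t))$ and $\Gr=G(\K)/G(\OO)$. The twisted Satake equivalence \cite{FL} attaches to each $V$ a twisted $G(\OO)$-equivariant perverse sheaf $\A_V$ on $\Gr$. After a choice of $\omega_X^{1/2}$, it gives a Hecke functor
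$$\Hk_V:D(\Bun_G)\to D(\Bun_G\times X).$$
We normalize it so that the trivial representation acts by $M\mapsto M\boxtimes\Ql$. If $E$ is a $Z(\Gn)$-local system on $X$ and $\gamma\in\Gamma$, we write $E^\gamma$ for the associated local system of rank one. Our result is the following.

\begin{thm}\label{main}
Let $E$ be a $Z(\Gn)$-local system on $X$. There are simple perverse sheaves $M_\gamma\in D(\Bun_G)$ of geometric origin, indexed by $\gamma\in\Gamma$, such that for every irreducible representation $V$ of $\Gn$ with central character $\delta$,
\begin{equation}\label{hecke}
\Hk_V(M_\gamma)\simeq\bigoplus_j\,(M_{\gamma+\delta}\boxtimes E^\delta)\otimes V_j[-j].
\end{equation}
In particular, if $E$ is trivial, then $\Aut=\bigoplus_\gamma M_\gamma$ is a nonzero semisimple perverse sheaf with
$$\Hk_V(\Aut)\simeq\bigoplus_j\,(\Aut\boxtimes\Ql)\otimes V_j[-j]\quad\text{for all }V .$$
\end{thm}

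The centralizer of a principal $SL_2$ is the center, so the theorem covers every Arthur parameter whose $SL_2$ is principal. By the Hecke property we mean one isomorphism (\ref{hecke}) for each $V$. We make no assertion about the compatibility of these isomorphisms with tensor products, or about the uniqueness of $\Aut$.

A sheaf with the property of $\Aut$ is called a \emph{theta sheaf}. Lysenko constructed theta sheaves for the double cover of $Sp_{2r}$ on any curve, using the Weil representation \cite{Ly1}. In \cite{Ly3} he constructed them for $G=SL_2$, any $n$, and $X=\PP$. The first problem listed in \cite[\S2]{Ly3} asks whether they exist for all $G$ and any curve. Theorem \ref{main} says that they do. There has since been much progress on the twisted theory, including the endoscopic description of the affine Hecke categories \cite{DLYZ} and the spectral action in the Betti setting \cite{Pa}. To our knowledge, however, the question was open for $n>2$ in positive genus, already for $SL_2$.

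\subsection{Outline of the proof}

We start from an idea of Singh \cite{Si}, which he attributes to Bezrukavnikov. In the twisted setting there is no constant sheaf. On the thick Grassmannian, or equivalently on $\Bun_G(\PP)$, one can use instead the intermediate extension $\F$ of the rank one local system on the open stratum. Let $H$ be the Langlands dual of $\Gn$. By \cite{KT}, the stalks of $\F$ match those of the constant sheaf on the Grassmannian of $H$. This lets Singh compare twisted sheaves for $G$ with ordinary sheaves for $H$.

In positive genus there is no open orbit from which to extend. But being constant from the point of view of $H$ can be expressed locally. The constant sheaf on an affine flag variety is pulled back along each of the $\PP$-fibrations given by the simple reflections. The simple reflections of the affine Weyl group of $H$ act on twisted sheaves with Iwahori level structure, and we impose the analogous condition for each of them. We call the resulting sheaves \emph{$H$-constant}.

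The main task is to show that nonzero $H$-constant sheaves exist. A simple reflection raises the top perverse degree of a complex by at most one. When it does raise the degree, it replaces the top cohomology by a quotient that is constant in the corresponding direction. It is therefore enough to find a complex whose top degree grows at the largest possible rate under translations. We take an Eisenstein series, and detect the growth in the cohomology of a Zastava space. This computation plays the role of the pole of the classical Eisenstein series.

In Section 3 we compute the Hecke functors on an $H$-constant sheaf, using the filtration by semi-infinite orbits. The decomposition theorem then gives (\ref{hecke}).

\subsection{Acknowledgements}

Besides \cite{Si} and \cite{Ly3}, we have borrowed from several sources. The treatment of non-integral reflections is that of Lusztig \cite{Lu} and Lusztig--Yun \cite{LY}. The action of translations on Eisenstein series with Iwahori level is familiar in the untwisted case, see \cite{NY}. Lemma \ref{filtration} is a twisted version of a computation of Arkhipov and Bezrukavnikov \cite{AB}. Theorem \ref{growth} can be viewed as the leading term of the metaplectic Gindikin--Karpelevich formula \cite{KP}, \cite{Mc}, although we do not use that formula.

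\section{Cohomology}

In this section we define $H$-constant sheaves and find them in the perverse cohomology of Eisenstein series.

\subsection{Rank one}

Fix $x\in X$. Choose an open set $X^\circ\ni x$, a function $z$ on $X^\circ$ with $dz$ nowhere zero, and a trivialization $e$ of $\omega_X^{1/2}$ over $X^\circ$. Write $e^2=\varphi\,dz$, and use $t=\varphi(y)(z-z(y))$ as the formal coordinate at $y\in X^\circ$. The Hecke kernels of \cite{FL} and \cite{Ly3} are spread along $X$ by their equivariance under the double cover of the group of coordinate changes. So over $X^\circ$, and in these coordinates, the Hecke functors for $G$ and for $T$ are convolutions with kernels that do not depend on $y$.

Let $Y$ be the stack of triples $(F,y,b)$, where $F\in\Bun_G$, $y\in X^\circ$, and $b$ is a reduction of $F_y$ to $B$. The projection
$$\pi:Y\to\Bun_G\times X^\circ$$
is a flag bundle of relative dimension $d_0=\dim G/B$. Put $\pi^\dagger=\pi^*[d_0]$. We will often use the following fact \cite[4.2.5, 4.2.6]{BBD}. For a smooth map with connected fibers, shifted pullback is fully faithful on perverse sheaves, and its image is closed under subquotients.

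Let $I\subset G(\OO)$ be the Iwahori subgroup over $B$, and let $W_\aff=W\ltimes\Lambda$. The line bundle $L$ defines a central extension of $G(\K)$ by $\Gm$, with maximal torus $\widehat T=T\times\Gm$. The stack $Y$ carries a $\widehat T$-torsor. For a Kummer local system $\xi$ on $\widehat T$, let $D_\xi$ be the category of complexes on this torsor that are equivariant against $\xi$. Then $D(Y)=D_{\xi_0}$ for $\xi_0=\Ql\boxtimes\LL_\zeta$.

For $w\in W_\aff$, let $\Delta_w$ be the extension by zero of the rank one equivariant local system on the Bruhat cell of $w$, shifted by the length $\ell(w)$. Convolution on the right gives functors
$$-\star\Delta_w:D_\xi\to D_{\xi w}.$$
We have $\Delta_w\star\Delta_{w'}\simeq\Delta_{ww'}$ when the lengths add.

An affine root, or its reflection, is \emph{integral} for $\xi$ if $\xi$ becomes trivial on the corresponding coroot. Let $\sigma$ be a simple reflection of $W_\aff$. The following two facts concern only the Levi subgroup of a minimal parahoric. They can be found in \cite[\S3]{LY}; see also \cite{Lu} and \cite{DLYZ}.

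\begin{enumerate}
\item[(R1)] If $\sigma$ is not integral for $\xi$, then $\Delta_\sigma$ is a clean extension and $\Delta_\sigma\star\Delta_\sigma$ is the unit. So $-\star\Delta_\sigma$ is an equivalence. It is $t$-exact, since it is given by both the $!$- and the $*$-direct image along an affine morphism.
\item[(R2)] If $\sigma$ is integral for $\xi$, then the twisting descends along the $\PP$-bundle $\pi_\sigma:Y\to Y_\sigma$ of type $\sigma$, and there is a distinguished triangle
$$P\to P\star\Delta_\sigma\to\pi_\sigma^*\pi_{\sigma*}P[1]\to .$$
\end{enumerate}

The coroot of the affine root with finite part $\alpha$ and level $m$ has central component $\pm2\hh q_\alpha m$. So this root is integral for $\xi_0$ exactly when $n_\alpha$ divides $m$. The integral reflections therefore generate
$$W^\circ=W\ltimes\Lo ,$$
which is the affine Weyl group of $H$. Its set $S^\circ$ of simple reflections consists of those of $W$ and one more. Every proper subset of $S^\circ$ generates a finite group.

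The stabilizer of $\xi_0$ in $W_\aff$ is $W^\sharp=W\ltimes\Ls$. For $w\in W_\aff$, let $\ell_\xi(w)$ be the number of positive affine roots that are integral for $\xi$ and are made negative by $w^{-1}$. On $W^\sharp$, the function $\ell^\circ=\ell_{\xi_0}$ is the length function of the extended affine Weyl group of $H$. We identify $\Gamma$ with the subgroup of elements of length zero, so that $W^\sharp=W^\circ\rtimes\Gamma$. For dominant $\lambda\in\Ls$ we have
$$\ell(t^\lambda)=\langle2\rho,\lambda\rangle,\qquad \ell^\circ(t^\lambda)=a(\lambda).$$

Let $s\in S^\circ$. We call a perverse sheaf $P\in D(Y)$ \emph{$s$-constant} if $P\star\Delta_s\simeq P[-1]$. We call it \emph{$H$-constant} if it is $s$-constant for every $s\in S^\circ$.

\begin{lem}\label{rankone}
\begin{enumerate}
\item[(a)] If $w,w'\in W^\sharp$ and $\ell^\circ(ww')=\ell^\circ(w)+\ell^\circ(w')$, then $\Delta_w\star\Delta_{w'}\simeq\Delta_{ww'}$.
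\item[(b)] For $\gamma\in\Gamma$, the functor $-\star\Delta_\gamma$ is a $t$-exact autoequivalence of $D(Y)$.
\item[(c)] Let $s\in S^\circ$ and let $P\in D(Y)$ be perverse. Then $P\star\Delta_s$ lies in perverse degrees $\leq1$, and $\pH^1(P\star\Delta_s)$ is an $s$-constant quotient of $P$. Subquotients of $s$-constant sheaves are $s$-constant.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v\in W_\aff$, and let $\sigma$ be a simple reflection of $W_\aff$. Suppose that $\sigma$ is not integral for $\xi_0v$. Then $\ell_{\xi_0}(v\sigma)=\ell_{\xi_0}(v)$, and by (R1) we have $\Delta_v\star\Delta_\sigma\simeq\Delta_{v\sigma}$ whether or not $v\sigma>v$. Suppose instead that $\sigma$ is integral for $\xi_0v$. Then passing from $v$ to $v\sigma$ changes $\ell_{\xi_0}$ and $\ell$ by the same amount $\pm1$.

A reduced word for $w'$ thus has exactly $\ell^\circ(w')$ letters that are integral at their place. Multiply $w$ by the letters of this word in turn. Under the hypothesis of (a), each integral letter must raise $\ell_{\xi_0}$, and so it raises $\ell$. This proves (a). A reduced word for $\gamma$ has no integral letters, so (b) follows from (R1).

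A reduced word for $s$ has one integral letter $\sigma$. Write it as $u\sigma u'$. The only positive integral root inverted by $s$ is its own root, so $s=u\sigma u^{-1}$. Convolution with $\Delta_u$ is a $t$-exact equivalence, and $\Delta_{u^{-1}}$ gives its inverse. It is therefore enough to prove (c) for an integral simple reflection $\sigma$ of $W_\aff$.

By \cite[4.2.6]{BBD}, the complex $\pi_\sigma^*\pi_{\sigma*}P[1]$ lies in degrees $\leq1$, and its cohomology in degree $1$ is the largest quotient of $P$ that is a pullback along $\pi_\sigma$. By (R2) the same is true of $P\star\Delta_\sigma$. In particular a $\sigma$-constant sheaf is a pullback. Conversely, if $P$ is a pullback, then
$$P\star\Delta_\sigma\simeq P\otimes R\Gamma_c(\mathbb A^1)[1]\simeq P[-1].$$
So the $\sigma$-constant sheaves are exactly the pullbacks, and these are closed under subquotients.
\end{proof}

\begin{lem}\label{constant}
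Let $P$ be $H$-constant.
\begin{enumerate}
\item[(a)] For $\gamma\in\Gamma$, the sheaf $P\star\Delta_\gamma$ is $H$-constant. If $\lambda\in\Ls$ is dominant with class $\gamma$, then $P\star\Delta_{t^\lambda}\simeq P\star\Delta_\gamma[-a(\lambda)]$.
\item[(b)] We have $P\simeq\pi^\dagger\,\pH^{d_0}(\pi_!P)$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\Gamma$ normalizes $S^\circ$, and $\Delta_\gamma\star\Delta_s\simeq\Delta_{\gamma s\gamma^{-1}}\star\Delta_\gamma$ by Lemma \ref{rankone}(a). This gives the first claim of (a). For the second, write $t^\lambda=w\gamma$ with $w\in W^\circ$, and use a reduced word for $w$ in $S^\circ$.

For (b), stratify the fiber product of $\pi$ with itself by relative position. This filters $\pi^*\pi_!P$ by the complexes $P\star\Delta_w[-\ell(w)]\simeq P[-2\ell(w)]$, for $w\in W$. Hence $\pH^{2d_0}(\pi^*\pi_!P)\simeq P$.
\end{proof}

\subsection{Eisenstein series}

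Let $\Bun_T^\mu$ classify $T$-bundles of degree $-\mu$, and let $q:\Bun_B^\mu\to\Bun_T^\mu$ be the projection. Both stacks are of finite type. The filtration of $\g$ by heights identifies the fiber of $L$ at a $B$-bundle with its fiber at the induced $T$-bundle. The same holds for $B^-$.

For $\lambda\in\Ls$, the Hecke functor $\Hk_T^\lambda$ transports a twisted complex along the modification $F_T\mapsto F_T(-\lambda y)$, using the rank one kernel at $t^\lambda$. We need the following result of Lysenko (\cite[Proposition 2.2]{Ly2}, recalled in \cite[\S2]{Ly3}). There are nonzero twisted local systems $\SSS^\mu$ on $\Bun_T^\mu$, for $\mu\in\Ls$, such that
\begin{equation}\label{torus}
\Hk_T^\lambda(\SSS^\mu)\simeq\SSS^{\mu+\lambda}\boxtimes E^\lambda\qquad(\lambda\in\Ls).
\end{equation}
Here $E$ is regarded as a local system for the maximal torus of $\Gn$. The opposite convention for Hecke functors replaces $E$ by its inverse, which does not affect Theorem \ref{main}.

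The $\SSS^\mu$ have finite monodromy. Indeed, by (\ref{torus}) they have finite monodromy along the Abel--Jacobi maps for $\Ls$-valued divisors. Since $\Ls$ has finite index in $\Lambda$, these maps account for a subgroup of finite index in the fundamental group.

Let $p:\Bun_B^\mu\to\Bun_G$ be the natural map. Let $p_I:\Bun_B^\mu\times X^\circ\to Y$ be the map that also remembers the reduction at $y$. Define
$$\Eis^\mu=p_!q^*\SSS^\mu\in D(\Bun_G),\qquad \EE^\mu=p_{I!}(q^*\SSS^\mu\boxtimes\Ql)\in D(Y).$$
These complexes are extended by zero from open substacks of finite type, so they are bounded above in the perverse $t$-structure. They are related by
\begin{equation}\label{push}
\pi_!\EE^\mu\simeq\Eis^\mu\boxtimes\Ql .
\end{equation}

\begin{lem}\label{shift}
For dominant $\lambda\in\Ls$ we have $\EE^\mu\star\Delta_{t^\lambda}\simeq\EE^{\mu+\lambda}\otimes E^\lambda[\langle2\rho,\lambda\rangle]$.
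\end{lem}

\begin{proof}
Since $\lambda$ is dominant,
\begin{equation}\label{cell}
It^\lambda I/I=U(\OO)t^\lambda I/I\simeq U(\OO)/t^\lambda U(\OO)t^{-\lambda}.
\end{equation}
Let $F_B$ be a $B$-bundle. By (\ref{cell}), a modification of $p_I(F_B,y)$ of type $t^\lambda$ is induced from a modification $F_B'$ of $F_B$, with $F_T'=F_T(-\lambda y)$. Conversely, $F_B$ is recovered from $F'_B$ by modifying by $t^{-\lambda}$ in a local trivialization of $F_B'$. The result does not depend on the trivialization, because $t^\lambda B(\OO)t^{-\lambda}\subset B(\OO)$. So $(F'_B,y)$ identifies the stack of these modifications with $\Bun_B^{\mu+\lambda}\times X^\circ$.

The kernel of $\Delta_{t^\lambda}$ is $U(\OO)$-equivariant. On this stack it is therefore the pullback of the kernel of $\Hk_T^\lambda$, shifted by $\langle2\rho,\lambda\rangle$. The lemma follows from base change and (\ref{torus}).
\end{proof}

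\subsection{Zastava spaces}

By Lemma \ref{rankone}, convolution with $\Delta_{t^\mu}$ raises the top perverse degree by at most $a(\mu)$. We will show that $\EE^0$ attains this bound up to a constant.

We begin with a local computation. For $\theta\in\Lambda$ put
$$S^\theta=U(\K)t^\theta\subset\Gr,\qquad Z_\theta=S^\theta\cap U^-(\K)t^0 .$$
The variety $Z_\theta$ is empty unless $\theta$ is a sum of positive coroots, and
\begin{equation}\label{dim}
\dim Z_\theta\leq\langle\rho,\theta\rangle ;
\end{equation}
see \cite[\S3]{MV} and \cite[\S6]{BFGM}. Along each of the two semi-infinite orbits, the determinant line is canonically identified with its fiber at the $T$-fixed point. The ratio of the two identifications is a function $f_\theta:Z_\theta\to\Gm$, well defined up to a constant factor.

\begin{lem}\label{local}
\begin{enumerate}
\item[(a)] If $\theta\notin\Lo$, then $R\Gamma_c(Z_\theta,f_\theta^*\LL_\zeta)=0$.
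\item[(b)] If $\theta=n_i\alpha_i^\vee$, then $Z_\theta\simeq\Gm\times\mathbb A^{n_i-1}$ and $f_\theta^*\LL_\zeta$ is constant.
\end{enumerate}
\end{lem}

\begin{proof}
The adjoint torus $T_{ad}$ acts on $Z_\theta$. It also acts on the determinant line bundle, which is defined in terms of $\g$, and it preserves both identifications. It acts trivially on the fiber at $t^0$. The fiber at $t^\theta$ is the relative determinant of $\g(\OO)$ and $\mathrm{Ad}(t^\theta)\g(\OO)$. By (\ref{killing}), $T_{ad}$ acts on it by $\pm2\hh\iota(\theta)$. Thus $f_\theta$ is an eigenfunction of this weight.

It follows that $f_\theta^*\LL_\zeta$ is equivariant against a Kummer local system on $T_{ad}$. Its cohomology vanishes unless that local system is trivial, that is, unless $\iota(\theta)\in nX^*(T_{ad})$. If $\theta=\sum m_i\alpha_i^\vee$, then $\iota(\theta)=\sum m_iq_{\alpha_i}\alpha_i$. The $\alpha_i$ form a basis of $X^*(T_{ad})$, so the condition says that $n_i$ divides $m_i$ for all $i$. This proves (a).

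In case (b), $Z_\theta$ lies in the Grassmannian of the rank one subgroup for $\alpha_i$. It consists of the points $x_{-\alpha_i}(ut^{-n_i})$ with $u\in(\OO/t^{n_i})^\times$. An invertible function on this variety is a constant times a power of $u(0)$. The torus $T_{ad}$ scales $u(0)$ by $-\alpha_i$, so for $f_\theta$ the exponent is $\pm2\hh n_iq_{\alpha_i}$. This is divisible by $N$.
\end{proof}

\begin{thm}\label{growth}
There is a constant $c$ such that for every nonzero dominant $\mu\in\Lo$, the complex $\EE^0\star\Delta_{t^\mu}$ has nonzero perverse cohomology in some degree $\geq a(\mu)-c$.
\end{thm}

\begin{proof}
Let $\mathcal T$ classify a $U^-$-bundle on $X$, together with a reduction to $B$ of the induced $G$-bundle at $x$ that is transversal to the $U^-$-structure. This is a stack of finite type. It has a map $r:\mathcal T\to Y$ lying over $x$, and $r^*L$ is canonically constant. So we have a functor
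$$\Phi=R\Gamma_c(\mathcal T,r^*(-))$$
on $D(Y)$. Since $r$ factors through an open substack of finite type, there is a constant $c$ such that $\Phi$ takes complexes in perverse degrees $\leq j$ to complexes in degrees $\leq j+c$. The local system $E^\mu$ is trivial for $\mu\in\Lo$. By Lemma \ref{shift}, it is therefore enough to prove that
\begin{equation}\label{goal}
H^{\langle2\rho,\mu\rangle+a(\mu)}\,\Phi(\EE^\mu)\neq0 .
\end{equation}

\emph{Step 1: the Zastava space.} By base change, $\Phi(\EE^\mu)=R\Gamma_c(Z,\LL)$. Here $Z$ classifies a $G$-bundle with a reduction to $U^-$ and a reduction to $B$ of degree $-\mu$, which are transversal at $x$. The $U^-$-structure trivializes $L$ on $Z$, and $\LL$ is the ordinary local system obtained from $\SSS^\mu$ by this trivialization.

The space $Z$ is the open Zastava space of the curve $X\setminus x$ \cite[\S2]{BFGM}. We recall its structure. The locus where the two reductions are not transversal is a divisor
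$$D=\sum_y\theta_y\,y=\sum_i D_i\,\alpha_i^\vee$$
of degree $\mu$ on $X\setminus x$, with each $D_i$ effective. The $T$-bundle of the $B$-reduction is $F^0_T(-D)$, where $F_T^0$ is the trivial bundle. Away from $D$ the two reductions trivialize the $G$-bundle. So the fiber of $Z$ over $D$ is $\prod_yZ_{\theta_y}$. On this fiber, $\LL$ is a direct sum of copies of $\boxtimes_yf_{\theta_y}^*\LL_\zeta$.

Write $\mu=\sum d_in_i\alpha_i^\vee$ and $d=\sum d_i$, so that $a(\mu)=2d$. Let
$$C=\prod_i(X\setminus x)^{(d_i)} .$$
The map $(D_i')\mapsto\sum n_iD_i'\,\alpha_i^\vee$ from $C$ to the space of all divisors $D$ is finite and injective. Its image is the locus where every $\theta_y$ lies in $\Lo$. By Lemma \ref{local}(a), the fibers over all other divisors have no cohomology. Hence
$$R\Gamma_c(Z,\LL)=R\Gamma_c(Z_C,\LL),$$
where $Z_C$ is the base change of $Z$ to $C$, with its reduced structure.

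\emph{Step 2: distinct points.} Let $C'\subset C$ be the dense open set where all $d$ points are distinct and lie in $X^\circ$. Let $Z'\subset Z_C$ be its preimage. Let $\widetilde C=\prod_i(X\setminus x)^{d_i}$, and let $\widetilde C'\to C'$ be the resulting \'etale cover. Our formal coordinates give an isomorphism
$$Z'\times_{C'}\widetilde C'\simeq\widetilde C'\times\prod_i\bigl(Z_{n_i\alpha_i^\vee}\bigr)^{d_i}.$$
By Lemma \ref{local}(b), $Z'$ is smooth and connected of dimension $\langle\rho,\mu\rangle+d$. By (\ref{dim}), its complement in $Z_C$ has smaller dimension. The group in (\ref{goal}) is therefore the top compactly supported cohomology of $Z'$ with coefficients in $\LL$. It remains to show that $\LL$ is constant on $Z'$.

On the product above, $\LL$ is an external tensor product. The factors on the spaces $Z_{n_i\alpha_i^\vee}$ are constant by Lemma \ref{local}(b). The factor on $\widetilde C'$ is the pullback of $\SSS^\mu$ along the map that modifies $F_T^0$ at the $d$ points. It is constant by $d$ applications of (\ref{torus}), since each $E^{n_i\alpha_i^\vee}$ is trivial. So $\LL|_{Z'}$ is the pullback of a local system $\mathcal M$ on $C'$, and $\mathcal M$ becomes constant on $\widetilde C'$.

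\emph{Step 3: collisions.} We must rule out a nontrivial action of the symmetric groups on $\mathcal M$. Choose $y_0\in X^\circ\setminus x$, and let $c_0\in C$ be the point where all $d$ points equal $y_0$. We construct a section of $Z_C\to C$ near $c_0$.

Choose equations $s_i$ for the universal divisors $n_iD'_i$ on a neighborhood $\mathcal V$ of $(y_0,c_0)$ in $X\times C$. Choose a neighborhood $C_0$ of $c_0$ over which these divisors are contained in $\mathcal V$. Let $\phi_i:SL_2\to G$ correspond to $\alpha_i$. Following Steinberg's cross-section \cite{St}, put
$$g=\prod_i\phi_i\begin{pmatrix}s_i&-1\\1&0\end{pmatrix}:\mathcal V\to G,$$
with the product taken in any fixed order. Let $v_i$ be a highest weight vector in the $i$-th fundamental representation. The factors with index $j\neq i$ fix $v_i$, and they preserve the grading by the coefficient of $\alpha_i$. So the coefficient of $v_i$ in $gv_i$ is $s_i$.

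On $\mathcal V$ take the trivial $G$-bundle, with its standard $U^-$-structure and with the $B$-reduction $gB$. By the last computation, their divisor of non-transversality is $\sum n_iD_i'\,\alpha_i^\vee$. Away from this divisor they are transversal, so the data are canonically isomorphic to the trivial bundle with its two standard reductions. We may therefore glue them to these trivial data on the complement of the divisor in $X\times C_0$. This defines a section $\tau:C_0\to Z_C$.

The local system $\tau^*\LL$ on $C_0$ agrees with $\mathcal M$ on $C_0\cap C'$. Its pullback to the preimage $\widetilde C_0\subset\widetilde C$ is constant on a dense open set, hence constant. The finite map $\widetilde C_0\to C_0$ has a single point over $c_0$. So it factors through no nontrivial connected \'etale cover of $C_0$, and it is surjective on fundamental groups. Thus $\tau^*\LL$ is constant, and so is $\mathcal M$. This proves (\ref{goal}).
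\end{proof}

\begin{rmk}
It is essential to use $T_{ad}$ in Lemma \ref{local}. The action of $T$ gives vanishing only for $\theta\notin\Ls$. When $\Gn$ has a center, that would leave too large a space of divisors in Step 1.
\end{rmk}

\subsection{The top cohomology}

When $\Eis^\mu\neq0$, let $\Theta^\mu$ be its highest nonzero perverse cohomology sheaf. For suitable $\mu$, this is the geometric counterpart of the residue of the Eisenstein series.

\begin{thm}\label{top}
There is a dominant $\mu\in\Lo$ such that $P=\pi^\dagger(\Theta^\mu\boxtimes\Ql)$ is nonzero and $H$-constant. Moreover, if $\kappa\in\Ls$ is dominant with class $\gamma$, then
$$P\star\Delta_\gamma\simeq\pi^\dagger(\Theta^{\mu+\kappa}\boxtimes E^\gamma).$$
\end{thm}

\begin{proof}
Fix a nonzero dominant $\lambda\in\Lo$ and a reduced word $t^\lambda=s_1\cdots s_l$ in $S^\circ$, where $l=a(\lambda)$. Since $t^\lambda$ has infinite order, every element of $S^\circ$ occurs in this word.

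For $m\geq1$ put $\EE_m=\EE^0\star\Delta_{t^{m\lambda}}$. This complex is bounded above, and it is nonzero by Theorem \ref{growth}. Let $j_m$ be its top perverse degree, and put $P_m=\pH^{j_m}(\EE_m)$. By Lemma \ref{rankone}(a),
$$\EE_{m+1}\simeq\EE_m\star\Delta_{s_1}\star\cdots\star\Delta_{s_l}.$$
By Lemma \ref{rankone}(c), we have $j_{m+1}\leq j_m+l$. So the sequence of integers $j_m-ml$ is non-increasing. It is bounded below by Theorem \ref{growth}. Hence there is an $m$ with $j_{m+1}=j_m+l$.

Put $Q_0=P_m$ and $Q_b=\pH^1(Q_{b-1}\star\Delta_{s_b})$ for $1\leq b\leq l$. Then $P_{m+1}\simeq Q_l$. By Lemma \ref{rankone}(c), each $Q_b$ is an $s_b$-constant quotient of $Q_{b-1}$. So $Q_l$ is a quotient of every $Q_b$, and it is $s_b$-constant for every $b$. Thus $P=P_{m+1}$ is nonzero and $H$-constant.

Put $\mu=(m+1)\lambda$, and let $\kappa$ be as in the statement. By Lemmas \ref{rankone} and \ref{constant}(a), the top cohomology of $\EE_{m+1}\star\Delta_{t^\kappa}$ is the $H$-constant sheaf $P\star\Delta_\gamma$. By Lemma \ref{shift}, this complex is a shift of $\EE^{\mu+\kappa}\otimes E^\gamma$.

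Now apply $\pi_!$, which raises perverse degrees by at most $d_0$. The sheaf $\pH^{d_0}\pi_!(P\star\Delta_\gamma)$ is nonzero by Lemma \ref{constant}(b). So it is the top cohomology of $\pi_!\EE^{\mu+\kappa}\otimes E^\gamma$. By (\ref{push}), it equals $\Theta^{\mu+\kappa}\boxtimes E^\gamma$. Lemma \ref{constant}(b) now gives the displayed formula. The case $\kappa=0$ identifies $P$.
\end{proof}

\section{Purity and the Hecke property}

It remains to pass from the translations $\Delta_{t^\lambda}$ to the functors $\Hk_V$. Convolution with a twisted $I$-equivariant complex on $\Gr$ is a functor from $D(Y)$ to $D(\Bun_G\times X^\circ)$. Let $\A_0$ be the unit of the Satake category. For $Q\in D(Y)$ we have
\begin{equation}\label{conv}
Q\star\A_0\simeq\pi_!Q,\qquad Q\star\A_V\simeq\Hk_V(\pi_!Q).
\end{equation}
In the second formula, the modification takes place at the given point of $X^\circ$.

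We use the description of the fiber functor in \cite[\S4]{FL}. Trivialize the determinant line along $S^\nu$ as above. Then
\begin{equation}\label{weights}
R\Gamma_c(S^\nu,\A_V)\simeq V^\nu[-\langle2\rho,\nu\rangle],
\end{equation}
where $V^\nu=0$ for $\nu\notin\Ls$.

\begin{lem}\label{filtration}
Fix $V$. If $\lambda\in\Ls$ is sufficiently dominant, then $\Delta_{t^\lambda}\star\A_V$ has a finite filtration with graded pieces $(\Delta_{t^{\lambda+\nu}}\star\A_0)\otimes V^\nu$.
\end{lem}

\begin{proof}
For dominant $\kappa$, the $I$-orbit $O_\kappa$ of $t^\kappa$ in $\Gr$ is $U(\OO)t^\kappa\subset S^\kappa$. It is an affine space of dimension $\langle2\rho,\kappa\rangle$, and $It^\kappa I/I$ maps isomorphically onto it.

Let $\Sigma$ be the support of $\A_V$. By (\ref{cell}), the convolution is a direct image along
$$U(\OO)\times^{t^\lambda U(\OO)t^{-\lambda}}t^\lambda\Sigma\longrightarrow\Gr .$$
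Only finitely many $S^\nu$ meet $\Sigma$, and the intersections are of finite type. So we can take $\lambda$ large enough that, for all these $\nu$, the coweight $\lambda+\nu$ is dominant and $t^\lambda(S^\nu\cap\Sigma)\subset U(\OO)t^{\lambda+\nu}$. The stalks of the convolution then vanish outside the orbits $O_{\lambda+\nu}$.

The preimage of $O_{\lambda+\nu}$ is a $U(\OO)$-equivariant bundle over the affine space $O_\lambda$, with fiber $S^\nu\cap\Sigma$. By (\ref{weights}),
$$R\Gamma_c(O_{\lambda+\nu},\Delta_{t^\lambda}\star\A_V)\simeq V^\nu[-\langle2\rho,\lambda+\nu\rangle].$$
The restriction of the convolution to $O_{\lambda+\nu}$ is $U(\OO)$-equivariant, so it is constant once the determinant line is trivialized. It is therefore a local system of rank $\dim V^\nu$, placed in degree $-\dim O_{\lambda+\nu}$. Its extension by zero is $(\Delta_{t^{\lambda+\nu}}\star\A_0)\otimes V^\nu$. The stratification by $I$-orbits gives the filtration.
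\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu$ and $P$ be as in Theorem \ref{top}. Choose a simple subquotient $M$ of $\Theta^\mu$, and put $Q=\pi^\dagger(M\boxtimes\Ql)$. This is a simple subquotient of $P$, so it is $H$-constant by Lemma \ref{rankone}(c).

Let $\gamma\in\Gamma$, and choose a dominant $\kappa$ in this class. By Lemma \ref{rankone}(b) and Theorem \ref{top}, the sheaf $Q\star\Delta_\gamma$ is a simple subquotient of $\pi^\dagger(\Theta^{\mu+\kappa}\boxtimes E^\gamma)$. The map $Y\to\Bun_G$ is smooth with connected fibers. Hence
$$Q\star\Delta_\gamma\simeq\pi^\dagger(M_\gamma\boxtimes E^\gamma)$$
for a simple subquotient $M_\gamma$ of $\Theta^{\mu+\kappa}$. This defines $M_\gamma$. It is of geometric origin, because $\SSS^{\mu+\kappa}$ has finite monodromy. By Lemma \ref{constant}(a), for every dominant $\lambda$ in the class $\gamma$ we have
\begin{equation}\label{translate}
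Q\star\Delta_{t^\lambda}\simeq\pi^\dagger(M_\gamma\boxtimes E^\gamma)[-a(\lambda)].
\end{equation}

Let $V$ be irreducible with central character $\delta$. We first compute the composition factors of $\Hk_V(M_\gamma)$ over $X^\circ$. Take $\lambda$ sufficiently dominant in the class $\gamma$. By Lemma \ref{filtration} and (\ref{conv}), the complex $\Hk_V\pi_!(Q\star\Delta_{t^\lambda})$ has a filtration with pieces $\pi_!(Q\star\Delta_{t^{\lambda+\nu}})\otimes V^\nu$.

By the Leray--Hirsch theorem, $\pi_!\pi^*$ is the tensor product with $R=H^\bullet(G/B)$. Substitute (\ref{translate}), and remove the common shift and the common factor $E^\gamma$. We find that over $X^\circ$ the complex $\Hk_V(M_\gamma)\otimes R$ has a filtration with pieces
$$(M_{\gamma+\delta}\boxtimes E^\delta)\otimes V^\nu\otimes R\,[-a(\nu)].$$
The space $R$ lies in even degrees, and the numbers $a(\nu)$ have the same parity for all weights $\nu$ of $V$. So all connecting maps in perverse cohomology vanish. We may now compare graded multiplicities of simple objects and cancel the Poincar\'e polynomial of $R$. It follows that over $X^\circ$ the sheaf $\pH^j\Hk_V(M_\gamma)$ has length $\dim V_j$, and all its composition factors are $M_{\gamma+\delta}\boxtimes E^\delta$.

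We now work over all of $X$. The complex $\Hk_V(M_\gamma)$ is the direct image, under a representable projective map, of a simple perverse sheaf of geometric origin. Locally in the smooth topology, that sheaf is the external product of $M_\gamma$, $\A_V$ and the constant sheaf on $X$. So the decomposition theorem and the relative hard Lefschetz theorem apply \cite[6.2.5, 6.2.10]{BBD}. (The reduction to finite fields in \cite[\S6.1]{BBD} works over any algebraically closed field.)

Both statements pass from varieties to our stack. Hard Lefschetz can be checked on smooth charts. By Deligne's criterion \cite{De}, it implies that $\Hk_V(M_\gamma)$ is the direct sum of its shifted perverse cohomology sheaves. These sheaves are semisimple on every open substack of finite type, since such a substack is the quotient of a variety by a connected group.

The same local product description shows that $\Hk_V(M_\gamma)$ is universally locally acyclic over $X$, as this property is preserved by proper direct image. So on no open substack does it have a nonzero summand supported over the finite set $X\setminus X^\circ$. Consequently all composition factors of $\pH^j\Hk_V(M_\gamma)$ are visible over $X^\circ$. A simple perverse sheaf is determined by any nonzero restriction to an open substack, so these factors all equal $M_{\gamma+\delta}\boxtimes E^\delta$ on $\Bun_G\times X$. The sheaf $\pH^j\Hk_V(M_\gamma)$ is then the intermediate extension of its restriction to any open substack of finite type that meets its support. It is therefore semisimple, and
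$$\pH^j\Hk_V(M_\gamma)\simeq(M_{\gamma+\delta}\boxtimes E^\delta)\otimes V_j .$$
This proves (\ref{hecke}). Summing over $\gamma$ gives the statement about $\Aut$.
\end{proof}

\begin{rmk}
For $X=\PP$ the construction returns the sheaf from which we started: one of the $M_\gamma$ is the intermediate extension $\F$ from the stratum of the trivial bundle. To see this, note that $M_0$ is the intermediate extension of a rank one local system from the stratum of some dominant $\lambda\in\Ls$. The preimage in $\Gr$ of the closure of this stratum meets $\overline{G(\OO)t^\lambda}$ exactly in the partial flag variety $Gt^\lambda$. So for the irreducible $V$ corresponding to these modifications, the stalk of $\Hk_V(M_0)$ at the trivial bundle is a shift of $H^\bullet(Gt^\lambda)$. By (\ref{hecke}), some $M_\gamma$ is nonzero on the open stratum, and so it equals $\F$.
\end{rmk}

\end{document}
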